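\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\Bun}{\on{Bun}}
\nc{\Shv}{\on{Shv}}
\nc{\Nilp}{{\on{Nilp}}}
\nc{\HL}{{\on{HL}}}
\nc{\QCoh}{\on{QCoh}}
\nc{\IndCoh}{\on{IndCoh}}
\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}
\nc{\Spec}{\on{Spec}}
\nc{\Spc}{\on{Sp}}
\nc{\pr}{\on{pr}}
\nc{\cG}{{\check G}}
\nc{\LS}{\on{LS}^{\on{restr}}_{\cG}}
\nc{\Poinc}{\on{Poinc}^{\on{Vac}}_!}
\nc{\BA}{{\mathbb A}}
\nc{\BC}{{\mathbb C}}
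\nc{\BF}{{\mathbb F}}
\nc{\BG}{{\mathbb G}}
\nc{\BP}{{\mathbb P}}
\nc{\BQ}{{\mathbb Q}}
\nc{\BT}{{\mathbb T}}
\nc{\BZ}{{\mathbb Z}}
\nc{\CA}{{\mathcal A}}
\nc{\CB}{{\mathcal B}}
\nc{\CE}{{\mathcal E}}
\nc{\CF}{{\mathcal F}}
\nc{\CG}{{\mathcal G}}
\nc{\CK}{{\mathcal K}}
\nc{\CL}{{\mathcal L}}
\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}
\nc{\CP}{{\mathcal P}}
\nc{\CS}{{\mathcal S}}
\nc{\CU}{{\mathcal U}}
\nc{\bC}{{\mathbf C}}
\nc{\bD}{{\mathbf D}}
\nc{\bff}{{\mathbf f}}
\nc{\sE}{{\mathsf E}}
\nc{\sF}{{\mathsf F}}
\nc{\sK}{{\mathsf K}}
\nc{\sP}{{\mathsf P}}
\nc{\sfe}{\underline{\mathsf e}}
\nc{\fa}{{\mathfrak a}}
\nc{\fg}{{\mathfrak g}}
\nc{\fm}{{\mathfrak m}}
\nc{\fn}{{\mathfrak n}}

\begin{document}

\title[Geometric Langlands in every characteristic]{Geometric Langlands for $\ell$-adic sheaves \\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
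We prove the restricted geometric Langlands equivalence for $\ell$-adic sheaves, for every connected reductive
group over every algebraically closed field of characteristic $p\neq \ell$. The spectral side is the whole stack of
Langlands parameters, and bad primes $p$ are allowed. The automorphic side is the category of Hecke-lisse
sheaves, which under the customary assumptions on $p$ is the category of sheaves with nilpotent singular support.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a smooth projective connected
curve over $k$, let $G$ be a connected reductive group, and let $\ell\neq p$. The restricted geometric Langlands conjecture,
\cite[Conjecture 21.2.7]{AGKRRV1}, predicts an equivalence of $\ol\BQ_\ell$-linear categories
$$\Shv_\Nilp(\Bun_G)\simeq \IndCoh_\Nilp(\LS).$$

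Gaitsgory and Raskin \cite[Theorem 1.3.9]{GR} identified the left-hand side with the direct summand of the right-hand side
that lives over a union $'\!\LS$ of connected components. Their theorem has two limitations. It does not show that
$'\!\LS$ is everything, unless $G=GL_n$. And it is subject to the assumptions on $p$ of
\cite[Sects. 14.4.1 and D.1.1]{AGKRRV1}. We remove both.

\sssec{}

The assumptions on $p$ serve to identify $\Shv_\Nilp(\Bun_G)$ with the category
$$\Shv_\HL(\Bun_G)\subset \Shv(\Bun_G)$$
of \emph{Hecke-lisse} sheaves, i.e., those whose Hecke transforms are lisse along $X$. This is the largest subcategory
on which the Hecke functors come from an action of $\QCoh(\LS)$. It makes sense for all $p$, and we take it as the
automorphic side.

\begin{thm} \label{t:intro}
For all $k$, $X$ and $G$, there is a $\QCoh(\LS)$-linear equivalence
$$\Shv_\HL(\Bun_G)\simeq \IndCoh_\Nilp(\LS).$$
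Under the assumptions of \cite{AGKRRV1}, it is the Langlands functor of \cite{GR}.
\end{thm}

A more precise statement is Theorem \ref{t:main}. Applying the inverse equivalence to skyscraper sheaves, we obtain:

\begin{cor}
In every characteristic, every $\cG$-local system on $X$ is the eigenvalue of a non-zero Hecke eigensheaf.
\end{cor}

\begin{rem}
For the primes excluded in \cite{AGKRRV1}, we do not give a microlocal description of $\Shv_\HL(\Bun_G)$.
Singular support of \'etale sheaves in characteristic $p$ plays no role in our proof.
\end{rem}

\ssec{Earlier work}

\sssec{}

For $GL_n$, eigensheaves with irreducible eigenvalue were constructed in \cite{FGV,Ga}. The equality $'\!\LS=\LS$ for general $G$
is \cite[Conjecture 1.3.10]{GR}. The closest result to ours is the preprint \cite{OAI}, which proves this conjecture in two regimes.
The first is $k=\ol\BF_q$, under the conditions on $p$ of the restricted theory. The second is arbitrary $k$, when in addition $p$ is very good
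and does not divide the order of the Weyl group.

Theorem \ref{t:intro} covers both regimes, and we do not use \cite{OAI}. It also applies, for example, to $E_8$ in characteristics
$2$, $3$ and $5$, and to symplectic and orthogonal groups in characteristic $2$.

\sssec{}

We rely on \cite{GR} for the equivalence in characteristic $0$ and for the properties of the specialization functor $\Spc$.
The precise inputs are listed in Sect.~\ref{ss:inputs}.

\ssec{Outline of the argument}

\sssec{}

Lift $X$ to characteristic $0$. A formal argument reduces the theorem to showing that certain automorphic sheaves
$\CF$ on the generic fiber of $\Bun_G$ have non-zero nearby cycles.

To a non-archimedean disc $D$ in the lifted curve we attach smooth integral models of $\Bun_G$. Their special fibers classify,
up to a gerbe, bundles on $\BP^1$ with deep level structure at $\infty$. If $D$ is tiny, then $\CF$ has non-zero nearby cycles on such a model.
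We need the same when $D$ grows to fill a residue disc.

If this fails, a boundedness argument produces a largest disc for which the nearby cycles $\Phi$ are non-zero. Maximality forces
the trace of Frobenius on $\Phi$ to have positive depth at $\infty$. On the other hand, the eigenvalue of $\CF$ is trivial on $D$, so the Hecke
operators act on $\Phi$ in a way that is constant along $\BA^1$.

\sssec{}

The contradiction comes from classical automorphic forms. We show that an automorphic function for $\BF_q(t)$, unramified on $\BA^1$,
with constant Hecke action has depth zero at $\infty$ (Theorem \ref{t:depth}). This uses the work of V.~Lafforgue and Genestier--Lafforgue,
which needs no condition on $p$.

\sssec{}

Several ideas are borrowed. Forcing a local parameter to ramify by inserting a tame character at another point of $\BP^1$ is due to
Gan--Harris--Sawin \cite{GHS}. We produce this character by a congruence of Taylor--Wiles type, and control the congruence by
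Tate cohomology, in the spirit of \cite{TV}. Nearby cycles for a curve that acquires a projective line appear in \cite{NY2}.
Increasing the radius of a disc up to a critical value is a standard device in the theory of $p$-adic differential equations.

\ssec{Organization}

\sssec{}

Sect.~\ref{s:main} states the main theorem and reduces it to a non-vanishing statement, Theorem \ref{t:nonvan}.
Sect.~\ref{s:functions} treats automorphic functions on the affine line. Sect.~\ref{s:models} constructs the models attached to a disc.
Sect.~\ref{s:nonvan} proves Theorem \ref{t:nonvan}.

\sssec{Conventions}

For sheaves and categories we follow \cite{GR}. We regard $G$ as a split group over $\BZ$, with Borel subgroup $B=TN$ and Weyl group $W$.
The letter $O$ denotes the ring of integers in a finite extension of $\BQ_\ell$, enlarged when necessary, and $\varpi$ is its uniformizer.

\section{The equivalence, and reduction to a non-vanishing theorem} \label{s:main}

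This section contains the categorical part of the proof.

\ssec{Statement}

\sssec{}

An object $\CF\in \Shv(\Bun_G)$ is Hecke-lisse if $\on{H}_V(\CF)$ belongs to $\Shv(\Bun_G)\otimes \on{QLisse}(X)$ for all $V\in \on{Rep}(\cG)$.
The category of such objects is acted on by $\QCoh(\LS)$. Beilinson's projector $\sP$ maps $\Shv(\Bun_G)$ to this category and is isomorphic to the
identity on it. These facts hold for abstract Hecke actions, see \cite[Theorem 8.1.4 and Sect. 13.4]{AGKRRV1}, and hence for all $p$.

\sssec{}

Lift $X$ to the ring of Witt vectors of $k$, and let $\sK$ be an algebraic closure of its fraction field. Then $\LS$ is a union of connected components
of the corresponding stack for $X_\sK$. Let
$$\bC_\sK\subset \Shv_\Nilp(\Bun_{G,\sK})$$
be the direct summand over these components, and let $\sP_\sK$ be Beilinson's projector followed by the projection to $\bC_\sK$.
Put $\bC_k:=\Shv_\HL(\Bun_{G,k})$, with projector $\sP_k$.

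Let $\Spc$ be the functor of nearby cycles from sheaves over $\sK$ to sheaves over $k$, see \cite[Sect. 4.1]{GR}.

\begin{mainthm} \label{t:main} Let $p$ be arbitrary.

\smallskip

\noindent{\em(i)} For every lift of $X$, the functor $\Spc$ restricts to an equivalence $\bC_\sK\to \bC_k$.

\smallskip

\noindent{\em(ii)} There is a $\QCoh(\LS)$-linear equivalence $\mathbb L_G:\bC_k\to \IndCoh_\Nilp(\LS)$.

\smallskip

\noindent{\em(iii)} It sends $\sP_k(\Poinc)$ to the image of the structure sheaf under the embedding
$\mathbf u^{\on{spec}}$ of \cite[Sect. 1.3.1]{GR}.
\end{mainthm}

By (iii) and adjunction, $\mathbb L_G$ has the two properties that characterize the Langlands functor in \cite[Corollary 1.3.6]{GR}.
So Theorem \ref{t:main} implies Theorem \ref{t:intro}.

\ssec{The inputs} \label{ss:inputs}

\sssec{}

We use the following results in characteristic $0$.

\begin{itemize}

\item[(Z1)] There is a $\QCoh(\LS)$-linear equivalence $\bC_\sK\simeq \IndCoh_\Nilp(\LS)$, normalized as in (iii). The summands of $\bC_\sK$
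over reducible local systems are generated by Eisenstein series of objects of the analogous categories for proper Levi subgroups.
See \cite[Theorems 1.3.9(ii) and 1.4.6, and Sect. 3.2]{GR}.

\item[(Z2)] Compact objects of $\bC_\sK$ are compact in $\Shv(\Bun_{G,\sK})$, and $\sP_\sK$ is right adjoint to the embedding.
See \cite[Theorem 16.4.10 and Proposition 17.2.3]{AGKRRV1} and \cite[Sect. 2]{GR}.

\item[(Z3)] The functor $\sP_\sK\boxtimes \on{Id}$ on $\Shv(\Bun_{G,\sK}\times \Bun_{G,\sK})$ takes values in the full subcategory
$\bC_\sK\otimes \Shv(\Bun_{G,\sK})$. See \cite[Sect. 1]{AGKRRV2}.

\end{itemize}

\sssec{}

We also use the following properties of $\Spc$. The references are to \cite{GR}.

\begin{itemize}

\item[(S1)] It commutes with external products and Hecke functors, and $\Spc\circ \sP_\sK\simeq \sP_k\circ \Spc$. The same holds on the product of $\Bun_G$
with another stack. In particular, $\Spc$ induces a $\QCoh(\LS)$-linear functor $\bC_\sK\to \bC_k$ (Sects. 4.1--4.3).

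\item[(S2)] For the diagonal $\Delta$ of $\Bun_G$ and the constant sheaf $\sfe$, the map $\Delta_!(\sfe)\to \Spc(\Delta_!(\sfe))$ is an isomorphism (Theorem 5.1.3).

\item[(S3)] It commutes with the constant term functors $\on{CT}_*$ (Sect. 7.4).

\item[(S4)] It sends $\Poinc$ to $\Poinc$ (Theorem 4.4.2, with the proof of Sect. 7.3).\footnote{For $p=2$, one passes to a finite extension of the
Witt ring in order to lift $\omega_X^{1/2}$. Property (S4) is needed only for Theorem \ref{t:main}(iii).}

\end{itemize}

These are statements about the ambient categories of sheaves. Their proofs do not involve singular support, and do not use the assumptions on $p$.

\ssec{From conservativity to an equivalence}

The next statement replaces the proof of Property (A) in \cite[Sect. 5]{GR}, and rests on the same geometric input.

\begin{prop} \label{p:formal}
The functor $\Spc:\bC_\sK\to \bC_k$ is essentially surjective. If it is conservative, then it is an equivalence.
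\end{prop}

\begin{proof}
Over either field, put $\langle \CA,\CB\rangle=\on{C}^\cdot_c(\Bun_G,\CA\otimes \CB)$ and
$\CK\star \CB=\pr_{1,!}(\CK\otimes \pr_2^*\CB)$. The kernel $\CK_?:=(\sP_?\boxtimes \on{Id})(\Delta_!\sfe)$ satisfies
$\CK_?\star \CB\simeq \sP_?(\CB)$. By (S1) and (S2), $\Spc(\CK_\sK)\simeq \CK_k$.

By (Z3), we can define $\mathsf T:\bC_k\to \bC_\sK$ by
$$\mathsf T(\CB)=\bigl(\on{Id}\otimes \langle \Spc(-),\CB\rangle\bigr)(\CK_\sK).$$
Then $\Spc(\mathsf T(\CB))\simeq \CK_k\star \CB\simeq \CB$. This proves the first assertion.

The natural maps $\langle \Spc(\CA),\Spc(\CB)\rangle\to \langle \CA,\CB\rangle$ define a natural transformation
$\eta:\mathsf T\circ \Spc\to \on{Id}$ on $\bC_\sK$. The map $\Spc(\eta)$ is the value at $\CK=\CK_\sK$ of the natural map
$$\Spc(\CK)\star \Spc(\CB)\to \Spc(\CK\star \CB).$$
For $\CK=\Delta_!\sfe$ this map is left inverse to the isomorphism given by (S2), so it is invertible. By (S1), it remains so after the projector
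is applied to the first variable. Thus $\Spc(\eta)$ is invertible. If $\Spc$ is conservative, then $\eta$ is invertible too.
\end{proof}

\ssec{Proof of Theorem \ref{t:main}}

\sssec{}

For an irreducible local system $\sigma$, let $\mathcal Z_\sigma$ be its component in $\LS$. Let $\bC_{\sK,\sigma}$ and $\bC_{k,\sigma}$ be
the corresponding summands. In Sect.~\ref{s:nonvan} we will prove:

\begin{thm} \label{t:nonvan}
For every irreducible $\sigma$, the category $\bC_{k,\sigma}$ is non-zero.
\end{thm}

\sssec{}

Granting this, we show by induction on the semi-simple rank that $\Spc$ is conservative on $\bC_\sK$.

Let $\Spc(\CF)=0$. By (S1) and (S3), the object $\sP_\sK(\on{CT}_*(\CF))$ has zero specialization for every proper Levi subgroup.
So it vanishes by induction. By (Z1) and (Z2), the components of $\CF$ over reducible local systems are zero.

For irreducible $\sigma$ we have $\bC_{\sK,\sigma}\simeq \QCoh(\mathcal Z_\sigma)$. The kernel of $\Spc$ on this category is a tensor ideal
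closed under colimits. If it is non-zero, it contains the skyscraper at the unique point of $\mathcal Z_\sigma$, and hence everything.
Essential surjectivity would then give $\bC_{k,\sigma}=0$, contrary to Theorem \ref{t:nonvan}.

Now (i) follows from Proposition \ref{p:formal}, (ii) from (i) and (Z1), and (iii) from (S1) and (S4).

\qed[Theorem \ref{t:main}]

\section{Automorphic functions on the affine line} \label{s:functions}

This section concerns functions over a finite field. It is independent of Sect.~\ref{s:main}.

\ssec{Statements}

\sssec{} \label{sss:q}

Fix a prime $r\neq p$ with $r>2|W|$. Throughout the section, $q$ is an even power of $p$ with $q\equiv 1 \bmod r$.

Let $t$ be the coordinate on $\BP^1$, and put $u=t^{-1}$, $\sF=\BF_q(\!(u)\!)$ and $\Gamma=G(\BF_q[t])$. Let $G_0=G(\BF_q[\![u]\!])$, with
congruence subgroups $G_n$. Then $G_n\backslash G(\sF)/\Gamma$ is the set of $\BF_q$-points of the stack
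$\Bun_G(\BP^1,n\infty)$ of bundles with level structure along $n\infty$.

Every bundle on $\BP^1$ is isomorphic to $\CO(\lambda)$ for a unique dominant coweight $\lambda$, which we call its \emph{type}.
The bundles of type $0$ form the \emph{open cell} $G_1/G_n$. A function on $G(\sF)/\Gamma$ is \emph{smooth} if it is invariant under some $G_n$.
For a closed point $a\in \BA^1$, let $T_{\lambda,a}$ be the sum over modifications at $a$ in relative position $\lambda$.

\sssec{}

For an open pro-$p$ subgroup $U$, let $e_U$ be the averaging idempotent. Let $\sE_0$ be the projector to depth zero.
It is defined on smooth $\BZ[1/p]$-linear representations, and commutes with Jacquet functors, see \cite[Appendix]{Da} and \cite{MP}.

By \cite[Theorem 1.6 and Sect. 4]{BKV}, on $G_n$-invariant vectors we have
\begin{equation} \label{e:BKV}
\sE_0=\sum_{\bff} (-1)^{\dim \bff}\, e_{G^+_\bff}.
\end{equation}
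Here $G_\bff^+$ is the pro-$p$ radical of the parahoric subgroup of a facet $\bff$. The sum is over a convex subcomplex of the
building, whose points lie within a distance from the base vertex bounded in terms of $n$ and the root system only.

\begin{thm} \label{t:depth}
Let $f:G(\sF)/\Gamma\to O/\varpi^m$ be a smooth function. Suppose that $T_{\lambda,a}f$ depends only on $\lambda$ and $\deg(a)$.
Then $\sE_0f=f$.
\end{thm}

\begin{prop} \label{p:cell}
Given $n$ and a type $\lambda$, there is a finite set $\Sigma$ of coweights, independent of $q$, with the following property.
Let $f$ be a $G_n$-invariant function on $G(\sF)/\Gamma$, with values in a $\BZ[1/p]$-module, such that $\sE_0f=f$. Then the value of $f$ at any point
of type $\lambda$ is a $\BZ[1/p]$-linear combination of the averages of $f$ over the sets
$$g\cdot G_1\Gamma/\Gamma, \qquad g\in G_0u^\Sigma G_0.$$
\end{prop}

\begin{proof}
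Below, ``bounded" means bounded independently of $q$. By \eqref{e:BKV}, $f(y)$ is a signed sum of averages over orbits $G_\bff^+y$, with $\bff$ bounded.

By the Birkhoff decomposition, after a bounded translation $\bff$ is a facet of the standard alcove and $y=u^\nu\Gamma$.
For each pair of opposite affine roots vanishing on $\bff$, the stabilizer of $y$ contains at least one of the two root subgroups. So its image in
$G_\bff/G_\bff^+$ contains a Borel subgroup, and $G_\bff^+y$ is an orbit of an Iwahori subgroup. Thus it is a bounded translate of an orbit
$\Omega_w=Iw\Gamma/\Gamma$ of the standard Iwahori subgroup $I$. Here $w$ is an element of bounded length in the extended affine Weyl group,
minimal in $wW$.

Let $a_w(g)$ be the average of $f$ over $g\Omega_w$. If $w$ has length zero, then $\Omega_w=wG_1\Gamma/\Gamma$ and we are done.
Otherwise choose a simple reflection $\mathsf s$ with $\mathsf sw<w$, and let $I_{\mathsf s}$ be its parahoric subgroup.
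Then $\Omega_{\mathsf sw}\sqcup \Omega_w$ is one $I_{\mathsf s}$-orbit, and its two parts have volumes in the ratio $q:1$. Hence
$$a_w(g)=\sum_{h\in I_{\mathsf s}/I}a_{\mathsf sw}(gh)-q\cdot a_{\mathsf sw}(g).$$
We conclude by induction on the length.
\end{proof}

\ssec{Decreasing the instability}

\sssec{}

For each simple root $\alpha_i$, fix a non-zero dominant element $\mu_i$ of the coroot lattice orthogonal to the other simple roots.
Call a type $\lambda$ \emph{small} if $\langle \alpha_i,\lambda-\mu_i\rangle\leq 0$ for all $i$. Each class in $\pi_1(G)$ contains finitely many small types.
The next lemma holds over $\BF_q$ and over $\ol\BF_q$.

\begin{lem} \label{l:modify}
Let $\CE$ have type $\lambda$, with $\langle \alpha_i,\lambda-\mu_i\rangle>0$. Then $\CE$ is a modification at $t=1$, in position $\mu_i$,
of a bundle $\CE'$ of type $\lambda-\mu_i$. All other modifications of $\CE'$ at $t=1$ in position $\mu_i$ have type $<\lambda$.
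\end{lem}

\begin{proof}
Take $\CE'=\CO(\lambda-\mu_i)$, and let $\CE''$ be a modification in position $\mu_i$. For the Weyl module $V^\nu$, the bundle $V^\nu_{\CE''}$ has poles of order
at most $\langle\nu,\mu_i\rangle$ relative to $V^\nu_{\CE'}$. Comparing line subbundles of maximal degree shows that $\CE''$ has type $\leq \lambda$.

Suppose equality holds. Take $\nu$ orthogonal to all simple coroots except the $i$-th. The line subbundle of maximal degree in $V^\nu_{\CE'}$ is
unique, and it must acquire a pole of order exactly $\langle\nu,\mu_i\rangle$. This confines $\CE''$ to the extremal semi-infinite orbit for the $i$-th maximal parabolic.
Since $\mu_i$ is central in the Levi subgroup, this orbit meets $\on{Gr}^{\mu_i}$ in a single point.
\end{proof}

\ssec{Congruences between cuspidal representations}

\sssec{}

In this subsection $\ell=r$. Let $L$ be a Levi subgroup of $G$, and put $C=L/[L,L]$.

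\begin{lem} \label{l:rigid}
Let $J_1,J_2$ be admissible $O$-torsion-free $O[L(\sF)]$-modules with $J_1/\varpi\simeq J_2/\varpi$. Let $\pi$ be an irreducible cuspidal
subquotient of $J_1\otimes \ol\BQ_r$. Then $J_2\otimes \ol\BQ_r$ contains a twist of $\pi$ by a character of $C(\sF)$.
\end{lem}

\begin{proof}
Let $L'\subset L(\sF)$ be the preimage of the maximal pro-$p$ subgroup of $C(\sF)$. It acts on the reduced building of $L$ with compact stabilizers
and finitely many orbits of facets. Since $\pi$ is cuspidal, it is projective as a representation of $L'$. The resolution of \cite[Theorem II.3.1]{SS} therefore gives,
for admissible $J$,
\begin{equation} \label{e:EP}
\dim\Hom_{L'}(\pi,J)=\sum_{\bff}(-1)^{\dim \bff}\dim\Hom_{L'_\bff/U_\bff}(\pi^{U_\bff}\otimes \on{or}_\bff,J^{U_\bff}).
\end{equation}
The sum is over orbits of facets, $U_\bff$ is a small open normal pro-$p$ subgroup of the stabilizer $L'_\bff$, and $\on{or}_\bff$ is the orientation character.

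We claim that the character of $\pi^{U_\bff}$ vanishes on elements of order divisible by $r$. If so, \eqref{e:EP} depends only on the Brauer characters of the
$J^{U_\bff}$. Hence $\Hom_{L'}(\pi,J_2\otimes \ol\BQ_r)$ is non-zero and finite-dimensional. An eigenvector for the abelian group $L(\sF)/L'$ gives the required embedding.

To prove the claim, put $U=U_\bff$ and choose an admissible $L(\sF)$-stable lattice $\pi_O$ in $\pi$. It suffices to show that the Tate cohomology
$\widehat H^*(\langle b\rangle,\pi_O^U)$ vanishes for every $b\in L'_\bff$ of order $r$. Indeed, $\pi_O^U$ is then projective over every cyclic subgroup of $L'_\bff/U$.

The element $b$ lies in $[L,L](\sF)$. Since $q\equiv 1\bmod r$ and $r\nmid |W|$, a facet stabilizer in this group has a Sylow $r$-subgroup contained in a split torus.
So we may assume $b\in T(\BF_q)$. Again because $r\nmid|W|$, the centralizer of $b$ is a proper Levi subgroup of $L$.
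Choose $a$ in its center, unbounded modulo the center of $L$, and put $U'=a^jUa^{-j}$. Matrix coefficients of $\pi$ have compact support modulo the center,
so $e_Ue_{U'}=0$ on $\pi$ for $j\gg 0$.

Put $U''=U\cap U'$. The three groups $U,U',U''$ have the same $b$-fixed points. As $r\neq p$, it follows that $b$ has exactly one fixed point on $U/U''$.
So $[U:U'']\equiv 1\bmod r$, and on $\pi_O^{U''}$ we have
$$[U:U'']\cdot e_U=\sum_{g\in U/U''}e_{U''}\,g=1+\sum_{i=0}^{r-1}b^i\phi\, b^{-i}$$
for some endomorphism $\phi$. The last sum acts by zero on Tate cohomology. Thus $e_U$ acts as the identity on $\widehat H^*(\langle b\rangle,\pi_O^{U''})$,
and by symmetry so does $e_{U'}$. Hence this group vanishes, and so does its summand $\widehat H^*(\langle b\rangle,\pi_O^{U})$.
\end{proof}

\ssec{Proof of Theorem \ref{t:depth}}

\sssec{} \label{sss:GL}

We use the following results, valid for all $p$. A cuspidal automorphic representation $\Pi$ with central character of finite order has a semi-simple
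Galois parameter $\tau$, compatible with the Satake isomorphism \cite{La}. At every place, the semi-simplified restriction of $\tau$ is the Genestier--Lafforgue parameter
of the local component of $\Pi$. Local parameters are compatible with parabolic induction, with twists by characters, and with class field theory for tori
\cite[Th\'eor\`emes 0.1 and 8.1]{GL}. Finally, Jacquet functors preserve admissibility over $O$ \cite[Corollary 1.5]{DHKM}.

\sssec{}

Let $\Gamma_1\subset \Gamma$ be the preimage of $N(\BF_q)$ under evaluation at $t=0$. Let $\BT$ be the tensor product of the spherical Hecke algebras
at the closed points of $\BG_m$. Fix a faithful representation $V$ of $\cG$. Let $\fa\subset \BT$ be the ideal generated by the differences of the operators
attached to $\Lambda^iV$ at two points of equal degree. It is defined over $\BZ[1/p]$, since $q$ is a square. We will prove:

\medskip

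\noindent($*$) {\it For any $\ell\neq p$, a smooth function $G(\sF)/\Gamma_1\to O/\varpi^m$ killed by $\sE_0$ and by a power of $\fa$ is zero.}

\medskip

The theorem follows by applying ($*$) to $(1-\sE_0)f$.

By induction, we may assume ($*$) for proper Levi subgroups and the restrictions of $V$ to their duals. Constant terms are compatible with the Satake isomorphism
and factor through Jacquet modules at $\infty$. So every function as in ($*$) is \emph{cuspidal}. Suppose that a non-zero one exists.

\sssec{}

Consider the free $O$-module on $G_n\backslash G(\sF)/\Gamma_1$, for $n\geq 1$, with the transposed operators. By Lemma \ref{l:modify}, it is finitely generated over the Hecke algebra at $t=1$.
In particular, $\BT$ acts on it through a finitely generated $O$-algebra. Hence we can choose the counterexample to be killed by a maximal ideal
$\fm\supset (\varpi,\fa)$ of $\BT$, and invariant under a finite index subgroup $\Xi$ of the central lattice $u^{X_*(Z_G)}$.

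The group $T(\BF_q)$ acts freely on $Y_n=G_n\backslash G(\sF)/\Xi\Gamma_1$ by right translations. Indeed, an element of $\Xi\Gamma$ conjugate into $G_n$ lies in $\Gamma$
and has $p$-power order. So the $\fm$-adic completion $M_n$ of $(1-\sE_0)\,O[Y_n]$ is flat over $O[T(\BF_q)]$.

The continuous dual of $M_n/\varpi$ consists of functions as in ($*$), hence of cusp forms. It is therefore finite, by Harder's theorem. So $M_n$ is a finitely generated projective
$O[T(\BF_q)]$-module. Put
$$\CL=\bigcup_n\, \Hom_O(M_n,O).$$
This is a non-zero admissible $O[G(\sF)]$-module of cusp forms, killed by $\sE_0$. For a character $\theta$ of $T(\BF_q)$, let $\CL_\theta\subset \CL$ be the eigenspace.
By projectivity,
\begin{equation} \label{e:cong}
\CL_\theta/\varpi \text{ depends only on } \theta \bmod \varpi.
\end{equation}

\sssec{} \label{sss:inertia}

Let $\Pi$ be a cuspidal representation contributing to $\CL_\theta$, and let $\tau$ be a parameter of $\Pi$. Modulo $\varpi$, the characteristic polynomial of
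a Frobenius element in $V\circ\tau$ depends only on the degree of the point. By Chebotarev's theorem, applied in a large and divisible degree,
all elements of the residual geometric monodromy group are unipotent.

So the geometric monodromy of $\tau$ on $\BG_m$ is pro-$\ell$, hence tame. Therefore \emph{the inertia groups at $0$ and at $\infty$ have the same image}, namely the geometric
monodromy group. This group is procyclic, and it consists of semi-simple elements because $\tau$ is semi-simple.

The component $\Pi_0$ has a vector on which the Iwahori subgroup acts by $\theta$. So it is a subquotient of a principal series whose character extends $\theta$, see \cite{MP}.
By Sect.~\ref{sss:GL}, the image of inertia is conjugate to the cyclic subgroup of $\check T$ dual to $\theta$.

\sssec{}

In particular, $\theta$ has $\ell$-power order whenever $\CL_\theta\neq 0$. By \eqref{e:cong}, $\CL_1\neq 0$. The parameters that occur in $\CL_1$ are geometrically trivial,
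so $\CL_1$ is killed by $\fa$.

The space of cusp forms on $Y_n$ killed by $\sE_0$ and $\fa$ is defined over $\BQ$, and we have just seen that it is non-zero for some $n$. Reduce a primitive integral vector in it modulo $r$.
This gives a counterexample to ($*$) for the prime $r$. So we may assume that $\ell=r$ in the construction of $\CL$.

\sssec{}

Choose a parabolic subgroup minimal among those for which the Jacquet module of $\CL_1$ is non-zero. Let $L$ be its Levi quotient, and let $J_\theta$ be the normalized Jacquet module of
$\CL_\theta$. An irreducible subquotient $\pi$ of $J_1\otimes\ol\BQ_r$ is cuspidal. By Sects.~\ref{sss:GL} and \ref{sss:inertia}, its parameter is trivial on inertia.

If $L=T$, then $\pi$ is an unramified character. This is impossible, since $\CL_1$ has positive depth.

Let $L\neq T$. As $r>2|W|$, there is a character $\theta$ of order $r$ that is non-trivial on every coroot, for instance one that factors through $2\rho$.
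By \eqref{e:cong}, $J_\theta/\varpi\simeq J_1/\varpi$. By Lemma \ref{l:rigid}, a twist of $\pi$ by a character is the cuspidal support of $\Pi_\infty$, for some $\Pi$
contributing to $\CL_\theta$.

For this $\Pi$, inertia at $\infty$ is conjugate into the center of $\check L$, so its centralizer has dimension greater than $\dim \check T$.
But inertia at $0$ is dual to $\theta$, so its connected centralizer is $\check T$. This contradicts Sect.~\ref{sss:inertia}.

\qed[Theorem \ref{t:depth}]

\section{The models attached to a disc} \label{s:models}

In this section $R$ is a valuation ring, of any rank, whose fraction field $K$ is algebraically closed of characteristic $0$.
Its residue field is $\BF=\ol\BF_p$, and $v$ denotes the valuation. Now $X$ denotes a smooth projective curve of genus $g$ over $R$, with a section $x$.

\ssec{Nearby cycles over valuation rings}

\sssec{} \label{sss:HS}

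An \emph{extension} of $R$ is a valuation ring $R'$ of an algebraically closed field $K'\supset K$, with $R'\cap K=R$.

On a scheme of finite presentation over $R'$, a constructible complex on the generic fiber has a unique universally locally acyclic (ULA) extension
\cite[Theorem 4.1]{HS}. We write $\Psi$ for its restriction to the closed fiber. The functor $\Psi$ is perverse t-exact. It commutes with smooth pullback,
proper pushforward and extension of $R'$, and it is transitive for composite valuations. See \cite[Sects. 4 and 6]{HS}.

\sssec{}

``Definable" refers to the theory of algebraically closed valued fields, with parameters in $K$. This theory is model complete and eliminates quantifiers \cite{Ro}.
In particular, a definable subset of the value group is a finite union of points and intervals, with endpoints in $v(K^\times)\cup\{\pm\infty\}$.
It has the same description over every extension.

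\begin{lem} \label{l:definable}
Let $Y\to S$ be a map of affine $R$-schemes of finite presentation. Let $\CA$ be a constructible complex of $O/\varpi$-modules on $Y_K$.
Then the condition on $a\in S(R')$ that $\Psi(\CA_a)\neq 0$ on $Y_a$ is definable, uniformly in $R'$.
\end{lem}

\begin{proof}
Fix $a\in S(R')$. The category of ULA complexes is compatible with filtered colimits of base rings \cite[Sect. 3]{HS}. So $a$ factors through a finitely presented
$S$-scheme $\Spec(A)$ with the following data: a function $h\in A$ with non-zero image in $R'$, and a ULA complex on $Y_A$ that agrees with $\CA$ over $A[1/h]\otimes K$.

At any point of $\Spec(A)$ over an extension of $R$ with $h\neq 0$, the nearby cycles are the fiber of this complex at the closed point. Its vanishing is a constructible
condition on $\Spec(A)$. Thus $a$ lies in a definable set on which the answer is constant. By the compactness theorem, finitely many such sets suffice.
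\end{proof}

\ssec{Construction of the models}

\sssec{}

Blow up $X\times \BA^1$ along $x\times 0$. Let $s$ be the coordinate on $\BA^1$, and let $Z$ be the strict transform of $X\times 0$.
For non-zero $s\in R'$, we obtain by base change a model $X_s$ of $X_{K'}$, with a Cartier divisor $Z\simeq X\otimes R'/s$. If $s$ is a unit, then $X_s=X$ and $Z$ is empty.

Suppose $v(s)>0$. Fix a local equation $z$ of $x$, and put $t=z/s$ and $u=s/z$. The closed fiber of $X_s$ is the union of the closed fiber of $X$
and a line $\BP^1$ with coordinate $t$, attached at $\infty$. Near the node, $Z$ is given by $u=0$.

Among the $K'$-points specializing to the closed point of $x$, those with $v(z)\geq v(s)$ form the \emph{disc} $D$, and the others form the \emph{annulus}.
Let $w$ be the valuation of $K'(X)$ at the generic point of $\BP^1$, with valuation ring $\CO_w$.

\sssec{}

Let $Q$ be a $G$-bundle on $X_{R'}$, pulled back to $X_s$. Let $\CG_n$ be the congruence subgroup of $\on{Aut}(Q)$ along $nZ$, i.e., the N\'eron blow-up of the unit section \cite{MRR}.
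It is a smooth affine group scheme with Lie algebra $\fg_Q(-nZ)$. Put
$$\CM_n(s,Q):=\Bun_{\CG_n}(X_s).$$
This is a smooth algebraic stack over $R'$ (see \cite{HR} for algebraicity), with generic fiber $\Bun_{G,K'}$. These stacks are the fibers of one smooth family over
$\BA^1\times \Bun_{G,R}$, which is equivariant for the scaling of $s$. If $s$ is a unit, then $\CM_n(s,Q)=\Bun_{G,R'}$.

\sssec{} \label{sss:Phi}

Let $v(s)>0$. Trivialize $Q$ near $x$, which is possible by \cite{DS}. Take $n\geq 1$ so large that $H^1(\fg_Q((n-1)x))=0$ on the closed fiber of $X$.

On that component, $\CG_n$ is the vector group $\fg_Q(nx)$. On $\BP^1$, its torsors are bundles with level structure along $n\infty$. Hence the closed fiber of
$\CM_n(s,Q)$ is a gerbe over $\Bun_G(\BP^1,n\infty)$ for a vector group, and the two stacks have the same sheaves.
So nearby cycles attach to a constructible complex $\CF$ on $\Bun_{G,K}$ a complex
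$$\Phi_{s,Q}(\CF) \text{ on } \Bun_G(\BP^1,n\infty).$$

Over the smooth curve $X_s-Z$, whose closed fiber is $\BA^1$, the group $\CG_n$ is reductive. Let $\on{H}_\lambda$ be the Hecke functor defined by the !-extension of the
constant sheaf on $\on{Gr}^\lambda$. Its kernel is ULA, with any of our coefficients, by the Bott--Samelson argument of \cite[Sect. 6.1]{GR}.
Therefore $\Phi_{s,Q}$ commutes with $\on{H}_\lambda$ at points of $X_s-Z$, also in families.

\sssec{}

Fix $s$ with $v(s)>0$. An \emph{$s$-equivalence} between $Q_1$ and $Q_2$ is an isomorphism over the function field that is regular at $w$ and at all points of the generic fiber outside $D$.
Given trivializations near $x$, its reduction at $w$ is an element $\ol g$ of the loop group at $\infty$.

\begin{lem} \label{l:equiv}
If $Q_1$ and $Q_2$ are $s$-equivalent, then $\Phi_{s,Q_1}(\CF)$ is the pullback of $\Phi_{s,Q_2}(\CF)$ under the map
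$\Bun_G(\BP^1,n_1\infty)\to \Bun_G(\BP^1,n_2\infty)$ given by translation by $\ol g$, for $n_1\gg n_2$. In particular, $\Phi_{s,Q}(\CF)$ is compatible with increasing $n$.
\end{lem}

\begin{proof}
Remove from $X_s$ the closures of the poles in $D$, and call the result $Y$. This is a neighborhood of $Z$. The scheme $Y-Z$ is smooth with irreducible fibers,
so a function regular on its generic fiber and at $w$ is regular. Hence the equivalence is regular on $Y-Z$, with a pole of finite order along $Z$.

It thus gives a homomorphism $\CG_{n_1}(Q_1)\to \CG_{n_2}(Q_2)$ over $Y$. Changing the structure group over $Y$, and keeping the underlying $G$-bundle on $X_s-Z$, we get a map
$\CM_{n_1}(s,Q_1)\to \CM_{n_2}(s,Q_2)$. It is the identity on generic fibers. On closed fibers it is a map of vector group gerbes over translation by $\ol g$, so it is smooth there.
Now apply smooth base change.
\end{proof}

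\begin{lem} \label{l:extend} Let $R'$ be an extension with residue field $\BF'$, and let $v(s)>0$.

\noindent{\em(a)} Let $\CP$ be a $G$-bundle on $X_{K'}$, with an extension of its generic fiber to $\CO_w$. Then there are a bundle $Q$ on $X_{R'}$ and a generic isomorphism $\CP\simeq Q$
that is regular at $w$ and outside $D$.

\noindent{\em(b)} Given $Q$, every point of $G(\BF'(\!(u)\!))/G(\BF'[\![u]\!])$ comes from an $s$-equivalence $Q'\simeq Q$ that is regular on $X_{K'}-x$.
\end{lem}

\begin{proof}
The affine Grassmannian with coordinate $\zeta$ is ind-proper, and is covered by the translates of the big cell by the $\zeta^\lambda$. So each of its $K'$-points extends to an $R'$-point,
which is represented by an element of $G(R'[\zeta^{\pm 1}])$. Its $\BF'$-points also lift to $R'$, because Schubert cells are smooth.

(a) By Steinberg's theorem, $\CP$ is generically trivial. A generic reduction to $B$ extends over the valuation ring $\CO_w$. So there is a generic trivialization $\psi$ regular at $w$.

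Let $a$ be a pole of $\psi$ in the annulus, and put $\zeta=u-u(a)$. This is a local coordinate at $a$, and it is a unit at $w$ and at the other points of the annulus.
So multiplying $\psi$ by an element of $G(R'[\zeta^{\pm 1}])$ removes the pole at $a$, and creates none at $w$ or in the annulus. Thus we may assume that $\psi$ has no poles in the annulus.

Modify $\CP$ inside $D$ so that $\psi$ has no poles there either. We obtain a $K'$-point of the Beilinson--Drinfeld Grassmannian, supported at sections disjoint from $x$.
It extends over $R'$ by ind-properness, and this gives $Q$.

(b) Lift the point to an element of $G(R'[u^{\pm 1}])$, and multiply the trivialization of $Q$ near $x$ by it. The only pole in the disc or the annulus is then $x$.
Apply the last step of (a).
\end{proof}

\ssec{Boundedness}

\begin{prop} \label{p:bounded}
There is a quasi-compact open $\CU\subset \Bun_{G,R}$ with the following property. For every non-zero $s\in R$ with $v(s)>0$, every $Q\in \Bun_G(R)$ is $s$-equivalent to a point of $\CU(R)$.
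\end{prop}

The rest of this subsection is the proof. ``Bounded" will mean independent of $s$ and $Q$.

\sssec{} \label{sss:norms}

Let $f\in H^0(X,\CO(jx))$ have non-zero reduction. In its expansion $\sum a_iz^i$, some $a_i$ with $i\leq 0$ is a unit. Hence, for all $f\in H^0(X_K,\CO(jx))$,
$$w(f)=\min_{-j\leq i\leq 0} v(a_is^i).$$
This has three consequences. First, a $w$-integral function on $X_K-x$ reduces to an element of $\BF[u]$. Second, $w$ is definable on rational functions of bounded degree.
Third, any finite-dimensional $K$-subspace of $K(X)^d$ has a $w$-integral basis whose reductions are linearly independent over $\BF$.
For the last two, clear denominators to reduce to $H^0(X_K,\CO(jx))$.

\sssec{}

Fix a closed embedding $G\hookrightarrow SL(V)=SL_d$ over $\BZ$. The quotient $G\backslash GL_d$ is affine. Its ring of functions is generated by $\det^{-1}$ and
finitely many $G$-invariant polynomials $I_j$ on $V^d$, among which we include $\det$.

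\begin{lem} \label{l:lattice}
There is an integer $c$ with the following property. Let $h\in GL_d(\BF(\!(u)\!))$ be such that all $I_j(h)$ lie in $\BF[\![u]\!]$ and $\on{ord}_u(\det h)\leq dg$.
Then $h\in G(\BF(\!(u)\!))\cdot u^{-c}\on{Mat}_d(\BF[\![u]\!])$.
\end{lem}

\begin{proof}
Otherwise, take a sequence $h_i$ for which the least such $c$ tends to infinity. The images $y_i$ in $G\backslash GL_d$ have coordinates with bounded poles.
They define a point over $\BF^*(\!(u)\!)$, where $\BF^*$ is a non-principal ultrapower of $\BF$. By the theorem of Steinberg and Borel--Springer, this point lifts to $GL_d(\BF^*(\!(u)\!))$.

Truncate the lift at a high order. For almost all $i$, we get a matrix $h'_i$ such that $(h'_i)^{\pm 1}$ have bounded poles and $y_i(h'_i)^{-1}$ is congruent to the base point modulo $u$.
Since $GL_d\to G\backslash GL_d$ is smooth, Hensel's lemma gives $h_i\in G(\BF(\!(u)\!))\cdot GL_d(\BF[\![u]\!])\cdot h'_i$. This is a contradiction.
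\end{proof}

\sssec{}

Fix $s$ and $Q$. Let $\Lambda\subset \BF(\!(u)\!)^d$ be the $\BF[\![u]\!]$-span of the reductions of the $w$-integral sections of $V_Q$ over $X_K-x$. It has rank $d$.
Every $I_j$ is integral on $d$-tuples of such reductions, by Sect.~\ref{sss:norms}. In particular $\det$ is, so $\Lambda$ is a lattice.
Choose a basis $h$ of $\Lambda$ consisting of such reductions, and put $\delta=\on{ord}_u(\det h)$.

Gluing $\Lambda$ to the trivial bundle on $\BA^1$ gives a vector bundle $\mathcal V$ on $\BP^1$ of degree $-\delta$. Sections of $V_Q(jx)$ reduce to sections of $\mathcal V(j\cdot 0)$.
By Riemann--Roch and Sect.~\ref{sss:norms}, these reductions span a space of dimension at least $d(j+1-g)$. Taking $j\gg 0$, we get $\delta\leq dg$.

By Lemmas \ref{l:lattice} and \ref{l:extend}(b), after an $s$-equivalence we may assume $\Lambda\subset u^{-c}\BF[\![u]\!]^d$. The reductions of sections of $V_Q(jx)$ then involve only the
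powers $t^i$ with $-j\leq i\leq c$. A space of such vectors whose rank over $\BF(t)$ is less than $d$ has dimension at most $(d-1)(j+c+1)$.
Fix $j$ with $d(j+1-g)>(d-1)(j+c+1)$. We conclude that there are
$$\xi_1,\dots,\xi_d\in H^0(X_K,V_Q(jx))$$
that form a basis of $V_Q$ over $\CO_w$. The integer $j$ is bounded.

\sssec{}

Consider pairs $(\CP,\xi)$, where $\CP$ is a $G$-bundle on $X_K$ and $\xi:\CO^d\to V_\CP(jx)$ is injective. They form a family of finite type, because the cokernel of $\xi$ has length $dj$
and $\Bun_G\to \Bun_{GL_d}$ is of finite type. Consider the definable set of triples $(s,\CP,\xi)$, with $v(s)>0$, for which all $I_j(\xi)$ are $w$-integral and $\det(\xi)$ is a $w$-unit.

For such a triple over any extension $R'$, we get an $\CO_w$-point of $G\backslash GL_d$. That is, we get an extension of $\CP$ to $\CO_w$ for which $\xi$ is a basis.
Lemma \ref{l:extend}(a) then provides a bundle $Q'$ on $X_{R'}$ and an isomorphism $\CP\simeq Q'$, regular outside $D$, that takes $\xi$ to a basis at $w$.

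Exhaust $\Bun_{G,R}$ by quasi-compact opens $\CU_i$. Consider the condition that one can choose $Q'\in \CU_i(R')$, with an isomorphism whose poles have total order at most $i$.
It is definable by Sect.~\ref{sss:norms}. Every triple over every extension satisfies it for some $i$. By the compactness theorem, one $i$ works for all triples,
and we take $\CU=\CU_i$.

\qed[Proposition \ref{p:bounded}]

\section{Proof of Theorem \ref{t:nonvan}} \label{s:nonvan}

We return to the setting of Sect.~\ref{s:main}. Fix an irreducible $\sigma$, and suppose that $\bC_{k,\sigma}=0$. Then $\Spc$ kills $\bC_{\sK,\sigma}$ for every lift of $X$.
We will derive a contradiction.

\ssec{Set-up}

\sssec{} \label{sss:D}

Let $\bD\subset \bC_{\sK,\sigma}\simeq \QCoh(\mathcal Z_\sigma)$ be the direct summand on which $Z_\cG$ acts trivially. It is non-zero. Being a direct summand of
$\Shv_\Nilp(\Bun_{G,\sK})$, it is stable under perverse truncations and subquotients. It is also stable under $\on{H}_\lambda$ at any point, for $\lambda$ in the coroot lattice.

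The group $\on{Aut}(\sigma)/Z_\cG$ is finite, so $\bD$ has a single compact generator. By (Z2), this generator is the !-extension of a constructible complex from a quasi-compact open
$\jmath:U\hookrightarrow \Bun_{G,\sK}$. Hence all objects of $\bD$ are !-extended from $U$. In particular, the generator has finitely many simple perverse constituents.
Let $\CF$ be their direct sum. It generates $\bD$.

We may assume that $\sigma$ takes values in $\cG(O)$, and that each simple summand $\CS$ of $\CF$ has a torsion-free perverse $O$-lattice $\CS^{\on{perv}}$, obtained by intermediate extension.
Put $\CA=\bigoplus_\CS\, \CS^{\on{perv}}/\varpi$. By t-exactness, $\Psi(\CF)$ and $\Psi(\CA)$ have the same support on every smooth model of $\Bun_G$.

Let $X'\to X$ be the finite \'etale Galois cover that trivializes $\sigma \bmod \varpi$. It lifts together with $X$.

\sssec{} \label{sss:R}

Let $k_0\subset k$ be a finitely generated field over which $X$ and a point $x$ are defined. Choose their lifts over the Witt ring of the perfection of $k_0$.
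Let $K_0$ be the fraction field of this ring, and let $K\subset \sK$ be its algebraic closure. The sheaf $\CF$ is defined over $K$, by \cite[Sect. 2.3]{GR}.

The curve $X$, the section $x$ and the cover $X'$ are defined over a finitely generated subring of the ring of integers of $K$. Choose a valuation ring of $\ol k_0$ that contains
the image of this subring, and whose restriction to $k_0$ has finite residue field. One obtains it from a flag at a smooth closed point of a model. Let $R\subset K$ be its preimage.

We are now in the setting of Sect.~\ref{s:models}. The cover $X'\to X$ is \'etale over $R$, and every finite extension of $K_0$ has finite residue field with respect to $R$.
By transitivity of nearby cycles, our assumption gives
\begin{equation} \label{e:absurd}
\Psi(\CF)=0 \text{ on } \Bun_{G,R}.
\end{equation}

\ssec{The critical disc}

\sssec{}

Let $\Theta$ be the set of values $v(s)>0$, for non-zero $s\in R$, such that $\Phi_{s,Q}(\CF)\neq 0$ for some $Q\in \Bun_G(R)$.

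\begin{prop} \label{p:min}
The set $\Theta$ has a least element.
\end{prop}

The proof has three steps.

\sssec{The set $\Theta$ is non-empty}

Choose a $K$-point $b$ of the support of $\CA$, near which $\CA$ is a shifted lisse sheaf on a closed substack. Extend $b$ to a bundle $Q$ over $R$, using the Beilinson--Drinfeld Grassmannian.
Lift $Q$ to a smooth affine chart $Y\to \Bun_{G,R}$.

On an \'etale neighborhood $Y'\to Y_K$ of $b$, the complex $\CA$ is a shifted constant sheaf on a closed subscheme. By Hensel's lemma, the following holds if $v(s)$ is large enough.
For a henselian local flat $R$-algebra $A$ dominating $R$, any $A$-point of $Y$ congruent to $Q$ modulo $s$ lifts to $Y'$ over $A\otimes K$.

Let $A$ be the strict henselization of a smooth chart of $\CM_n(s,Q)$ at the trivial torsor. The universal $G$-bundle over $A$ is trivial on the exceptional line, so it descends to $X_A$.
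Its restriction to $Z$ is $Q$. So it is classified by an $A$-point of $Y$ congruent to $Q$ modulo $s$.

Thus the stalk of $\Psi(\CA)$ at the trivial torsor is, up to a shift, the cohomology of a non-zero constant sheaf on a non-empty scheme. It is non-zero, so $v(s)\in \Theta$.

\sssec{The set $\Theta$ is definable}

Suppose that $\Phi=\Phi_{s,Q}(\CF)$ is non-zero. Let $\lambda$ be minimal among the types at which it has a non-zero stalk. We claim that $\lambda$ is small.

If not, Lemma \ref{l:modify} shows that $\on{H}_{\mu_i}(\Phi)$, taken at $t=1$, has a non-zero stalk of type $\lambda-\mu_i$. But by Sects.~\ref{sss:Phi} and \ref{sss:D}, this complex is $\Phi_{s,Q}$ of an object of $\bD$.
Since $\CF$ generates $\bD$, its stalks vanish wherever those of $\Phi$ do. This contradicts minimality.

By Proposition \ref{p:bounded} and Lemma \ref{l:equiv}, we may restrict to $Q\in \CU(R)$, and use one value of $n$. The sheaf $\CF$ lives on finitely many components of $\Bun_G$,
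so only finitely many small types occur. Hence the non-vanishing of $\Phi_{s,Q}(\CF)$ is detected on one quasi-compact open in the family $\CM_n$ over $\BA^1\times \CU$.
Apply Lemma \ref{l:definable} to $\CA$ and to smooth affine covers of this open and of the base. It follows that $\Theta$ is definable.

\sssec{The infimum is attained} \label{sss:eps}

Let $\gamma\geq 0$ be the infimum of $\Theta$. Let $K'$ be an algebraic closure of $K(\epsilon)$. Extend $v$ to $K'$ so that $v(\epsilon)$ is positive and smaller than every positive element of $v(K^\times)$.
Let $R'$ be the valuation ring, and put $R''=R'[1/\epsilon]$. Both $R'$ and $R''$ are extensions of $R$.

Suppose $\gamma\notin\Theta$. Then $\Theta$ contains an open interval with left endpoint $\gamma$. By definability, there is a pair $(s,Q)$ over $R'$, with $v(s)=\gamma+v(\epsilon)$,
for which the nearby cycles are non-zero on the above quasi-compact open. By transitivity, they are also non-zero over $R''$, where $s$ has valuation $\gamma$.

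If $\gamma=0$, then $s$ is a unit in $R''$, and this contradicts \eqref{e:absurd}. If $\gamma>0$, then model completeness gives $\gamma\in \Theta$, which is again a contradiction.

\qed[Proposition \ref{p:min}]

\sssec{}

From now on, fix $(s,Q)$ with $v(s)=\min\Theta>0$ and $\Phi_{s,Q}(\CF)\neq 0$.

\begin{lem} \label{l:cells}
For every $g\in G(\BF(\!(u)\!))$, the restriction of $g^*\Phi_{s,Q}(\CF)$ to the open cell has zero compactly supported cohomology.
\end{lem}

\begin{proof}
By Lemmas \ref{l:equiv} and \ref{l:extend}(b), it suffices to treat $g=1$, with $Q$ replaced by an arbitrary bundle over $R$. Put $\Phi=\Phi_{s,Q}(\CF)$, and let $\Omega$ be the open cell.
It is an affine space, whose points are jets $h(u)$ with $h(0)=1$.

Let $R'\subset R''$ be as in Sect.~\ref{sss:eps}. For all $s'\in R$ with $0<v(s')<v(s)$, the nearby cycles for $(s',Q)$ vanish on $\Omega$. By Lemma \ref{l:definable}, the same holds
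for $s'=s/\epsilon\in R'$.

We compute these nearby cycles in two stages. Over $R''$, scaling by $\epsilon$ identifies $\CM_n(s/\epsilon,Q)$ with $\CM_n(s,Q)$, and rescales the coordinate $u$.
So the first stage gives the geometric generic fiber, over the $\epsilon$-line, of the complex
$$\CB(h,\epsilon)=\Phi(h(u/\epsilon)) \quad \text{on } \Omega\times \BG_m.$$
The second stage takes nearby cycles of $\CB$ at $\epsilon=0$. Since they vanish, the !- and *-extensions of $\CB$ to $\Omega\times \BA^1$ agree.
Hence the !-extension has zero costalk at $(1,0)$.

The complex $\CB$ is equivariant for the action $c\cdot(h(u),\epsilon)=(h(cu),c\epsilon)$, which contracts $\Omega\times \BA^1$ to $(1,0)$. By the contraction principle, the costalk is
$$\on{C}^\cdot_c(\Omega\times \BG_m,\CB)\simeq \on{C}^\cdot_c(\Omega,\Phi)\otimes \on{C}^\cdot_c(\BG_m).$$
Therefore $\on{C}^\cdot_c(\Omega,\Phi)=0$.
\end{proof}

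\ssec{Integral structures}

\sssec{}

Fix a simple summand $\CS$ of $\CF$ with $\Phi_{s,Q}(\CS)\neq 0$. We would like to take a trace of Frobenius, but $\sigma$ need not have a Weil structure.
So we work modulo $\varpi^m$, with the lattice
$$\CS_O:=\jmath_!\jmath^*(\CS^{\on{perv}}).$$
Since $U$ is quasi-compact, each derived reduction $\CS_O/\varpi^m$ is defined over a finite extension of $K_0$. Note also that $\End(\CS_O)=O$.

In the next two proofs we identify $K$ with $\BC$ and use the classical topology. The first lemma is an integral case of \cite[Theorem 14.1.5]{AGKRRV1}.

\begin{lem} \label{l:SS}
After enlarging $U$, the complex $\CS_O$ has nilpotent singular support.
\end{lem}

\begin{proof}
The sheaf $\CS^{\on{perv}}$ has nilpotent singular support, because its generic microlocal stalks are lattices in those of $\CS$.

By \cite[Sect. 9]{DG}, we may assume that $U$ is the first term of an exhaustion $U_0\subset U_1\subset \cdots$ of the relevant components, of the following kind.
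Each $U_{i+1}-U_i$ is the isomorphic image of $\Bun_P\times_{\Bun_M}Y$, where $P$ is a parabolic and $Y\subset \Bun_M$ is an open on which $H^1(\fn_P)=H^0(\fn_P^-)=0$.
Higgs fields at such points take values in $\on{Lie}(P)$. So it suffices to show that if $\CB$ on $U_{i+1}$ has nilpotent singular support, then so does its *-restriction to $Y$.

Pull $\CB$ back along the smooth map $\Bun_{P^-}\times_{\Bun_M}Y\to U_{i+1}$. The result is equivariant for an action of $\BG_m$ that contracts the source onto $Y$.
So its restriction to $Y$ is its direct image, which can be computed on a bundle of closed balls. The Euler field is transversal to the boundary spheres and annihilates the singular support.

By \cite[Sect. 5.4]{KS}, a covector $\xi$ in the singular support of the direct image therefore pulls back to a singular covector at some point of the fiber.
By contraction, the same holds at the point of $Y$. There the covector is $\xi$ itself, viewed as a Higgs field for $G$. So $\xi$ is nilpotent.
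\end{proof}

\begin{lem} \label{l:constant}
Put $\Phi_m=\Phi_{s,Q}(\CS_O/\varpi^m)$. For all $\lambda$ and $d$, the $d$-fold Hecke transform $\on{H}_\lambda^d(\Phi_m)$ on
$\Bun_G(\BP^1,n\infty)\times \BA^d$ is pulled back from the first factor.
\end{lem}

\begin{proof}
By Lemma \ref{l:SS} and \cite[Theorem 1.2.1]{NY1}, which allows coefficients in $O$, the Hecke transforms of $\CS_O$ are locally constant along $X^d$.

First take the kernels attached to $O$-free representations of $\cG$. Let $\gamma\in \pi_1(X)$ act through one of the $d$ legs, with representation $V$.
The excursion construction gives an action of the algebra $(\CO(\cG)\otimes \End(V))^\cG$ on the Hecke transform. The tautological element acts by $\gamma$,
and invariant functions act by excursion operators on $\CS_O$. The latter are the scalars given by $\sigma$, since $\End(\CS_O)=O$.
By the Cayley--Hamilton identity, $\gamma$ is annihilated by the characteristic polynomial of $\sigma(\gamma)$ on $V$.

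So elements of $\pi_1(X')$ act unipotently modulo $\varpi$. On a simple perverse constituent, the monodromy is finite and $\pi_1(X')^d$ acts through a normal $\ell$-subgroup, hence trivially.
Thus every constituent of the Hecke transform of $\CS_O/\varpi^m$ becomes constant along the curve after pullback to $(X')^d$. By d\'evissage, the same holds for the kernel of $\on{H}_\lambda$.

The pullback of $X'$ to $X_s-Z$ is finite \'etale. It splits over the closed fiber $\BA^1$, which maps to a point of $X$. Hence the nearby cycles of each constituent are constant along $\BA^d$.
Pullback along an affine space is fully faithful, so this property is stable under cones. Now apply Sect.~\ref{sss:Phi}.
\end{proof}

\ssec{End of the proof}

\sssec{}

The complex $\Phi_{s,Q}(\CS)$ is non-zero and perverse up to a shift. Choose an $\BF$-point $y$ at which its stalk has Euler characteristic $\nu\neq 0$.
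Let $\Sigma$ be the set given by Proposition \ref{p:cell} for $n$ and the type of $y$.

For $g\in G(\BF[\![u]\!])\,u^\Sigma\, G(\BF[\![u]\!])$, consider the compactly supported cohomology of $g^*\Phi_{s,Q}(\CS_O)$ on the open cell. We can compute all of these at one sufficiently deep level.
They are then the stalks of one constructible complex of $O$-modules on a variety of finite type. By Lemma \ref{l:cells}, they are torsion.
So a single power $\varpi^c$ kills the identity endomorphisms of all of them.

Choose $m$ with $\varpi^c\nu\neq 0$ in $O/\varpi^m$.

\sssec{}

The data $s$, $Q$ and $\CS_O/\varpi^m$ are defined over a finite extension of $K_0$, whose residue field is finite by Sect.~\ref{sss:R}. A lift of Frobenius in its decomposition group gives
a Weil structure on $\Phi_m$ over some $\BF_q$. Passing to a power, we arrange that $q$ is as in Sect.~\ref{sss:q}, that $y$ is rational, and that Frobenius acts as the identity on the stalk at $y$.
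Let
$$f:G_n\backslash G(\sF)/\Gamma\to O/\varpi^m$$
be the trace function. Then $f(y)=\nu$.

The function $f$ satisfies the hypothesis of Theorem \ref{t:depth}. Indeed, twist the space of $d$ distinct ordered points of $\BA^1$ by a $d$-cycle. We get a geometrically connected variety over $\BF_q$,
whose rational points map onto the closed points $a$ of degree $d$. By the trace formula, the value of $T_{\lambda,a}f$ at a given bundle is the trace function of a Weil complex on this variety.
That complex is geometrically constant by Lemma \ref{l:constant}. So its trace function is constant.

Thus $\sE_0f=f$. By Proposition \ref{p:cell}, $f(y)$ is a linear combination of averages of $f$ over the sets $gG_1\Gamma/\Gamma$, with $g\in G_0u^\Sigma G_0$.
By the trace formula, each of these averages is killed by $\varpi^c$. Hence $\varpi^c\nu=0$ in $O/\varpi^m$, contrary to the choice of $m$.

\qed[Theorem \ref{t:nonvan}]

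\begin{thebibliography}{AGKRRV2}

\bibitem[AGKRRV1]{AGKRRV1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky,
{\it The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[AGKRRV2]{AGKRRV2} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky,
{\it Duality for automorphic sheaves with nilpotent singular support}, arXiv:2012.07665.

\bibitem[BKV]{BKV} R.~Bezrukavnikov, D.~Kazhdan and Y.~Varshavsky, {\it On the depth $r$ Bernstein projector}, arXiv:1504.01353.

\bibitem[Da]{Da} J.-F.~Dat, {\it Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu {\bf 8} (2009).

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, {\it Finiteness for Hecke algebras of $p$-adic groups}, arXiv:2203.04929.

\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, {\it Compact generation of the category of D-modules on the stack of $G$-bundles on a curve},
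Camb. J. Math. {\bf 3} (2015).

\bibitem[DS]{DS} V.~Drinfeld and C.~Simpson, {\it $B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. {\bf 2} (1995).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\it On the geometric Langlands conjecture}, J. Amer. Math. Soc. {\bf 15} (2002).

\bibitem[Ga]{Ga} D.~Gaitsgory, {\it On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. {\bf 160} (2004).

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, {\it Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[GHS]{GHS} W.~T.~Gan, M.~Harris and W.~Sawin, with an appendix by R.~Beuzart-Plessis, {\it Local parameters of supercuspidal representations}, arXiv:2109.07737.

\bibitem[GL]{GL} A.~Genestier and V.~Lafforgue, {\it Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

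\bibitem[HR]{HR} J.~Hall and D.~Rydh, {\it Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory {\bf 13} (2019).

\bibitem[HS]{HS} D.~Hansen and P.~Scholze, {\it Relative perversity}, arXiv:2109.06766.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, {\it Sheaves on manifolds}, Springer (1990).

\bibitem[La]{La} V.~Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem[MRR]{MRR} A.~Mayeux, T.~Richarz and M.~Romagny, {\it N\'eron blowups and low-degree cohomological applications}, arXiv:2001.03597.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, {\it Jacquet functors and unrefined minimal K-types}, Comment. Math. Helv. {\bf 71} (1996).

\bibitem[NY1]{NY1} D.~Nadler and Z.~Yun, {\it Spectral action in Betti geometric Langlands}, arXiv:1611.04078.

\bibitem[NY2]{NY2} D.~Nadler and Z.~Yun, {\it Automorphic gluing functor in Betti geometric Langlands}, arXiv:2105.12318.

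\bibitem[OAI]{OAI} OpenAI, {\it The restricted geometric Langlands equivalence in positive characteristic}, preprint (September 2026), github.com/openai/math.

\bibitem[Ro]{Ro} A.~Robinson, {\it Complete theories}, North-Holland (1956).

\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, {\it Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES {\bf 85} (1997).

\bibitem[TV]{TV} D.~Treumann and A.~Venkatesh, {\it Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. {\bf 183} (2016).

\end{thebibliography}

\end{document}
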